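\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\len}{len}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}

\title{Squeezing thin sets and packing small fibers of moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimension at least $14$, width and volume are, up to a dimensional constant, the only obstructions to moving a compact set with connected complement into a polydisc by a Hamiltonian diffeomorphism. For sufficiently thin sets, volume is asymptotically the only obstruction to embedding into any connected symplectic manifold. We also show that in these dimensions every small closed Lagrangian submanifold, for instance a small monotone Clifford torus, has arbitrarily many disjoint Hamiltonian copies in a fixed Darboux chart.
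\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Backgrounds}

Every moment map on a closed symplectic manifold $M$ has a rigid fiber. Entov and Polterovich \cite{EP06} found a non-displaceable one, Kawasaki and Orita \cite{KO} a pseudoheavy one, and Mak, Sun and Varolgunes \cite{MSV} a heavy one. The examples in \cite{KO} also show that a quasi-state may spread its mass over several fibers. This leads one to ask how much rigidity the remaining fibers retain, in particular the small, displaceable ones.

\begin{definition}
The \emph{packing number} of a compact subset $X$ of $M$ is the supremum of the integers $m$ for which there are Hamiltonian diffeomorphisms $\varphi_1,\dots,\varphi_m$ of $M$ with $\varphi_1(X),\dots,\varphi_m(X)$ pairwise disjoint.
\end{definition}

A non-displaceable set has packing number one. A set of mass $\tau>0$ for a Hamiltonian-invariant symplectic quasi-state has packing number at most $1/\tau$.

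On a closed surface every circle has finite packing number. Polterovich and Shelukhin \cite{PS} proved finiteness for certain displaceable toric fibers in non-monotone $S^2\times S^2$. Hind and Kerman \cite{HK} and Faisal \cite{Fa} found obstructions to packings by integral Lagrangian tori. On the other hand, Chekanov's classification \cite{Ch} gives infinite packings by some product tori in dimension at least six, and related constructions disprove Lagrangian Poincar\'e recurrence \cite{BS,Scm}; see \cite{BCC} for an overview. These constructions use tori whose group of periods is dense in $\RR$. They leave the following question open.

\begin{problem}\label{prob:packing}
Does a small monotone Lagrangian torus, such as the Clifford torus in a Darboux ball, have finite packing number?
\end{problem}

For $w\in\CC$ put $a(w)=\pi|w|^2$, and let $D(b)=\{a<b\}$. We write
\begin{gather*}
P(b_1,\dots,b_N)=D(b_1)\times\dots\times D(b_N),\\
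P^N(b)=D(b)^N,\qquad Z^N(b)=D(b)\times\CC^{N-1}.
\end{gather*}
Any number of copies of a torus fit into a cylinder $Z^N(b)$, and their union has volume zero. So Problem \ref{prob:packing} is related to the existence of embedding obstructions which behave like volume but are not controlled by it. Among polydiscs there are none.

\begin{theorem}[Guth \cite{Gu}]\label{thm:guth}
There is a constant $\Gamma=\Gamma(N)$ such that $P(b_1,\dots,b_N)$ embeds symplectically into $P(b_1',\dots,b_N')$ whenever $\Gamma\min b_i\le\min b_i'$ and $\Gamma\prod b_i\le\prod b_i'$.
\end{theorem}

For a set which is far from convex, Theorem \ref{thm:guth} only sees the volume of an enclosing polydisc.

\begin{problem}\label{prob:guth}
Does Theorem \ref{thm:guth} remain true when the source is an arbitrary compact set with connected complement?
\end{problem}

\subsection{Main results}

We solve both problems in dimension $2N\ge14$. We say that $X\subset\CC^N$ \emph{can be moved into} $Y$ if a compactly supported Hamiltonian diffeomorphism of $\CC^N$ maps $X$ into $Y$. Volume means Lebesgue measure.

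\begin{theorem}[Main Theorem]\label{thm:main}
For every $N\ge7$ there is a constant $C$ with the following property. Every compact subset $X$ of $Z^N(b)$ with connected complement can be moved into the polydisc $P(T,Cb,\dots,Cb)$ whose volume is $\vol X+(Cb)^N$.
\end{theorem}

No regularity of $X$ is assumed. For an arbitrary compact set $X$, let $\widehat X$ be the union of $X$ and the bounded components of its complement.

\begin{corollary}\label{cor:guth}
For every $N\ge7$ there is a constant $C$ with the following property. Let $X\subset\CC^N$ be compact and let $P=P(b_1,\dots,b_N)$. If $X$ can be moved into $Z^N(C^{-1}\min b_i)$ and $C\vol\widehat X\le\vol P$, then $X$ can be moved into $P$.
\end{corollary}

With $C=1$ both conditions are necessary. For thin sets the volume condition becomes sharp, whatever the target.

\begin{corollary}\label{cor:fill}
Let $M$ be a connected symplectic manifold of finite volume and dimension $2N\ge14$, and let $\eta>0$. There is $b>0$ such that every compact set $X\subset Z^N(b)$ with connected complement and $\vol X\le(1-\eta)\vol M$ has a neighborhood which embeds symplectically into $M$.
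\end{corollary}

The next theorem answers Problem \ref{prob:packing} negatively.

\begin{theorem}\label{thm:packing}
For every $N\ge7$ there is a constant $C$ with the following property. Let $X\subset P^N(b)$ be a compact set whose projection to the last $N-1$ factors has measure zero, for example a closed Lagrangian submanifold. Then for every $m$ there are $m$ Hamiltonian isotopies, compactly supported in $P^N(Cb)$, which take $X$ to pairwise disjoint sets.
\end{theorem}

Thus, in any symplectic manifold of dimension at least $14$, all closed Lagrangian submanifolds in a sufficiently small Darboux chart have infinite packing number. On a closed toric manifold this applies to every fiber near a vertex of the moment polytope. We do not know whether these results hold for $2\le N\le6$.

The proofs use no holomorphic curves. In Section \ref{sec:main} we put $X$ under the graph of a Hamiltonian and reduce the results to a one-sided estimate in Hofer's geometry. In Section \ref{sec:order} we derive this estimate from a comparison between a bump function and a rescaled copy of it. Section \ref{sec:toric} proves the comparison by rearranging fibers of the standard moment map. The essential rearrangement, built in Section \ref{sec:lantern}, is a packing of an eight-dimensional toric domain which comes from the lantern relation.

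Several tools are borrowed. Regions bounded by graphs of Hamiltonians come from Lalonde and McDuff \cite{LM}. The partial order and the commutator estimate are due to Eliashberg and Polterovich \cite{ElP00,ElP93}. One-sided Hofer norms are studied in \cite{Mc}. Lemma \ref{lem:lattice}(1) is a variant of Sikorav's trick \cite{Si}, and Lemma \ref{lem:chekanov} is Chekanov's move \cite{Ch}. Identities and inequalities in Hamiltonian groups were applied to ball packings in \cite{Ed,OA}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We put $n=N-1$ and write $\CC^N=\CC\times\CC^n$. We use the following standard consequences of the theorems of Schoenflies, Moser and Smale.
\begin{itemize}
\item[(S1)] A compactly supported symplectomorphism of an open disc is generated by a compactly supported Hamiltonian.
\item[(S2)] Two finite, strictly nested families of smooth closed discs with the same areas in an open disc are related by such a map. If each family has two members, the map can be prescribed on the closed annulus between them to be any symplectomorphism matching the inner boundaries.
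\item[(S3)] A compactly supported symplectomorphism of the cylinder $(0,\infty)\times\RR/\ZZ$, with first coordinate $s$, is generated by a Hamiltonian which vanishes for small $s$ and equals $\mu s+c(t)$ for large $s$, with $\mu\in\ZZ$.
\end{itemize}

\subsection{Hamiltonians and their graphs}

Our convention is $\iota_{X_H}\omega=-dH$. The flow of $H$ is $\varphi_H^t$ and $\varphi_H=\varphi_H^1$. The path $\varphi_H^t\varphi_G^t$ is generated by $H_t+G_t\circ(\varphi_H^t)^{-1}$. The subscript $c$ indicates compact support.

Let $U=(-A,A)^{2n}\subset\CC^n$. On $\Ham_c(U)$ we have the Calabi homomorphism $\Cal(\varphi_H)=\int_0^1\int_UH_t$. Write $\varphi\le\psi$ if $\varphi^{-1}\psi$ is generated by a nonnegative Hamiltonian. This relation is transitive and invariant under left and right multiplication, and $H\le G$ implies $\varphi_H\le\varphi_G$. Put
\[
\rho(\varphi)=\inf\Bigl\{\int_0^1\max H_t\,dt\Bigm|\varphi_H=\varphi\Bigr\}.
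\]
Here all Hamiltonians are compactly supported in $U$. The function $\rho$ is nonnegative, subadditive and conjugation invariant, and it vanishes if $\varphi\le\id$.

A \emph{cutoff} is a function $E\in C_c^\infty(U)$ with values in $[0,1]$ which is nonincreasing along rays from the origin. Bounding $H_t$ by a time-dependent multiple of $E$, we see that
\begin{equation}\label{eq:cutoff}
\rho(\varphi)<s\quad\Longrightarrow\quad\varphi\le\varphi_{sE}
\end{equation}
for every cutoff $E$ which equals $1$ on a sufficiently large compact subset of $U$.

The following estimate is proved in Section \ref{sec:order}.

\begin{theorem}\label{thm:order}
Let $n\ge6$. There are a constant $C_1\ge1$ and an open cube $Z\subset(-C_1,C_1)^{2n}$ such that, whenever $A\ge C_1$, every $\varphi\in\Ham_c(Z)$ satisfies
\[
\rho(\varphi)\le C_1+|\Cal\varphi|/\vol U\qquad\text{in }\Ham_c(U).
\]
\end{theorem}

To turn it into an embedding, let $t\in\RR/\ZZ$ be an angular coordinate on $\CC\setminus\{0\}$ for which the area form is $dt\wedge a$. For a Hamiltonian $F$ on $\CC^m$ which is $1$-periodic in time, put
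\[
Y_r(\alpha,F)=\Bigl\{(w,z_1,\dots,z_r)\in\CC\times(\CC^m)^r\Bigm|a(w)<\alpha+\sum_jF_{t(w)}(z_j)\Bigr\}.
\]
We use this only when the right side of the inequality is positive, and we include the points with $w=0$.

\begin{lemma}\label{lem:graph}
Let $F,F'$ be $1$-periodic Hamiltonians, compactly supported in a convex open neighborhood $W$ of $0\in\CC^m$, with $\varphi_F=\varphi_{F'}$. Let $\alpha,\delta>0$ and assume one of the following.
\begin{itemize}
\item[(a)] $|F|,|F'|\le c$ and $\alpha>3rc$.
\item[(b)] $F,F'\ge0$, and $F$ is autonomous and nonincreasing along rays.
\end{itemize}
Then $Y_r(\alpha,F')$ is carried into $Y_r(\alpha+\delta,F)$ by an isotopy whose Hamiltonian at time $s$ has the form $\chi(a(w))\sum_jB^s_{t(w)}(z_j)$, with $B$ compactly supported in $W$. The function $\chi$ is compactly supported in $(0,\alpha+3rc+1)$ in case \textup{(a)} and in $(\alpha/2,\infty)$ in case \textup{(b)}.
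\end{lemma}

\begin{proof}
For $0<s\le1$ put $F^{(s)}_t(z)=sF_t(z/\sqrt s)$, and define $F'^{(s)}$ likewise. Then $\psi^s_t=\varphi^t_{F'^{(s)}}(\varphi^t_{F^{(s)}})^{-1}$ is a smooth loop in $t$. The path $\psi^s_t\varphi_F^t$ is generated by
\[
F^s_t=F'^{(s)}_t+(F_t-F^{(s)}_t)\circ(\psi_t^s)^{-1}.
\]
We have $F^1=F'$, and $F^s\to F$ uniformly as $s\to0$. Fix $s_0>0$ with $F^{s_0}<F+\delta/r$. In case (a) we have $|F^s|\le3c$. In case (b) we have $F^{(s)}\le F$, so $F^s\ge0$.

Let $G^s$ be the compactly supported Hamiltonian of the loop $\xi^s_t=\psi^s_t(\psi^1_t)^{-1}$. The pullback of $\omega$ by $(t,z)\mapsto\xi^s_t(z)$ is $\omega-dt\wedge d(G^s_t\circ\xi^s_t)$. Hence
\[
\Psi^s(a,t,z_1,\dots,z_r)=\Bigl(a+\sum_jG^s_t(\xi^s_tz_j),\ t,\ \xi^s_tz_1,\dots,\xi^s_tz_r\Bigr)
\]
is a symplectomorphism of $\RR\times\RR/\ZZ\times(\CC^m)^r$. We have $\Psi^1=\id$, and $\Psi^s$ takes the graph of $\alpha+\sum_jF'_t(z_j)$ to the graph of $\alpha+\sum_jF^s_t(z_j)$.

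Let $B^s_t$ be the compactly supported Hamiltonian of $s\mapsto\xi^s_t$. The vector field generating $\Psi^s$ differs from the Hamiltonian vector field of $\sum_jB^s_t(z_j)$ by a symplectic field $f\partial_a$. Such an $f$ depends only on $s$ and $t$. It vanishes where no $z_j$ lies in $W$, so $f=0$.

Multiply this Hamiltonian by a function $\chi(a)$ which is $1$ near the range of all the graphs, and run the isotopy from $s=1$ to $s=s_0$. It moves the graphs as before and fixes a neighborhood of $\{w=0\}$. So it takes $Y_r(\alpha,F')$ onto $Y_r(\alpha,F^{s_0})$.
\end{proof}

\begin{proposition}\label{prop:squeeze}
Let $n$, $C_1$, $Z$ and $U$ be as in Theorem \ref{thm:order}, and let $H\in C_c^\infty(Z)$ be nonnegative. Some element of $\Ham_c(\CC\times U)$ fixes $D(1)\times U$ pointwise and maps $\{(w,z)\in\CC\times U\mid a(w)<2+H(z)\}$ into
\[
D\Bigl(C_1+4+\frac{\int H}{\vol U}\Bigr)\times U.
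\]
\end{proposition}

\begin{proof}
Put $s=C_1+1+\int H/\vol U$. By Theorem \ref{thm:order} and \eqref{eq:cutoff}, we have $\varphi_{sE}=\varphi_H\varphi_V$ for a cutoff $E$ and some $V\ge0$. After a change of time, $V$ vanishes near $t=0,1$. Then $F'_t=H+V_t\circ\varphi_H^{-t}$ is periodic, $F'\ge H$ and $\varphi_{F'}=\varphi_{sE}$. Apply Lemma \ref{lem:graph}(b) with $F=sE$, $r=1$, $\alpha=2$ and $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
Take $A=C_1$. After a scaling and a translation, it suffices to treat $X\subset D(1)\times Z$ and to find isotopies supported in $W=D(C_1+5)\times U$.

Let $v=(2,0)\in\CC\times\CC^n$. The sets $X+iv$, $1\le i\le m$, are disjoint. The projection of $X$ to $Z$ is a compact null set. Hence there is $H\ge0$ with $\int H\le1$ such that $X+[0,m]v$ lies in $\{a<2+H\}$. Let $\theta$ be given by Proposition \ref{prop:squeeze}. Then $\theta(X)=X$, and $\theta(X+sv)\subset W$ for $0\le s\le m$. These sets are the images of $X$ under a Hamiltonian flow, namely the conjugate by $\theta$ of the flow of translations. Cut it off inside $W$, away from their union.
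\end{proof}

\subsection{Putting a compact set under a graph}

\begin{proposition}\label{prop:under}
Let $Z\subset\CC^n$ be an open cube, $n\ge1$. Let $X\subset\CC\times Z$ be compact with connected complement, and let $\eta>0$. There is a nonnegative $H\in C_c^\infty(Z)$ with $\int H<\vol X+\eta$ such that $X$ can be moved into $\{a(w)<H(z)\}$.
\end{proposition}

The planar slices of $X$ may enclose large holes. The next lemma turns an opening in one slice into openings in most slices.

Fix $0<\lambda<1$ and an integer $k$. Divide a closed cube $Q\subset\CC^n$ into $2^{2nk}$ equal closed cubes and shrink each of them about its center by the factor $\lambda$. We call the resulting cubes the \emph{cells} of $Q$.

\begin{lemma}\label{lem:open}
Let $\Pi=[-2,2]\times[-\sigma,\sigma]$, with coordinates $(x,y)$, and let $z_0$ be an interior point of $Q$. Let $Y\subset\Pi\times Q$ be compact and disjoint from $\{|x|\ge1\}$ and from $[-2,2]\times\{0\}\times\{z_0\}$. If $k$ is large, there is a Hamiltonian isotopy supported in the interior of $\Pi\times Q$ after which the following holds. For every cell $c$ there is a compactly supported smooth function $f\colon(-2,2)\to(-\sigma,\sigma)$ such that $\operatorname{graph}(f)\times c$ misses $Y$.
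\end{lemma}

\begin{proof}
Obtain the subdivision of $Q$ by $m=2nk$ rounds of bisection. Put $d=1/(8m)$ and $\tau_i=1+4di$. We arrange inductively that every box $B$ of round $i$ has two properties.
\begin{itemize}
\item Over $B$, the set $Y$ lies in $\{|x|<\tau_i\}$.
\item For some cell $c\subset B$ and some $f$ supported in $(-\tau_i,\tau_i)$ with $|f|<\sigma$, the set $\operatorname{graph}(f)\times c$ misses $Y$.
\end{itemize}
For large $k$ this holds in round $0$ with $f=0$.

Given $B$, $c$, $f$ and $\tau=\tau_i$, let $c'$ be the corresponding cell in the other half of $B$. The translation from $c$ to $c'$ is generated by an affine function which vanishes on the line through their centers. Cutting it off, we obtain $\ell$, supported in the interior of $B$, with $\varphi_\ell(c)=c'$ and $|\ell|\le2^{-k}(\operatorname{diam}Q)^2$.

Choose $f'$, supported in $(-\tau_{i+1},\tau_{i+1})$ and with $|f'|<\sigma$, as follows. It equals $f-\varepsilon$ for $|x|\le\tau$, it is negative for $\tau\le|x|\le\tau+d$, and it equals $-3\sigma/4$ for $\tau+d\le|x|\le\tau+3d$. For small $\varepsilon>0$, the set $\operatorname{graph}(f')\times c$ misses $Y$. Next choose a function $\chi(x,y)$ such that
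\begin{itemize}
\item $\supp\chi\subset\{|x|<\tau+3d,\ f'(x)<y<\sigma\}$;
\item $\chi=1$ near the part of $\operatorname{graph}(f)$ where $|x|\le\tau+2d$;
\item on $\{|x|\ge\tau+2d,\ |y|\le\sigma/2\}$ it depends only on $x$, and $|\partial_x\chi|\le2/d$.
\end{itemize}
The time-one map of $\chi\ell$ is $\theta(w,z)=\bigl(\varphi_\chi^{\ell(z)}w,\ \varphi_\ell^{\chi(w)}z\bigr)$. It fixes $\operatorname{graph}(f')\times c$ pointwise, so this set misses $\theta(Y)$.

Consider $\theta^{-1}(\operatorname{graph}(f)\times c')$. Points with $|x|\le\tau+2d$ go to $\operatorname{graph}(f)\times c$. The other points keep their coordinate $x$, because $2|\ell|/d<\sigma/2$ for large $k$. So $\operatorname{graph}(f)\times c'$ also misses $\theta(Y)$. Since $\theta$ is supported over $B$ and in $\{|x|<\tau_{i+1}\}$, both halves of $B$ now have the two properties. In round $m$ every box contains exactly one cell.
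\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:under}]
Choose $\Omega=D(T_0)$ with $X\subset\Omega\times Z$. Choose finitely many disjoint closed cubes $Q\subset Z$, and for each $Q$ finitely many disjoint closed squares $S\subset\Omega$, such that the boxes $S\times Q$ miss $X$ and
\begin{equation}\label{eq:boxes}
T\vol Z-\sum\vol(S\times Q)<\vol X+\eta
\end{equation}
for some $T>T_0$. For each $Q$ choose an interior point $z_Q$ and disjoint arcs $\alpha_S\subset D(T)$, one for each of its squares. The arc $\alpha_S$ starts inside $S$, crosses $\partial S$ and $\partial\Omega$ once each and transversally, avoids the other squares, and ends with a radial segment outside $\overline\Omega$.

\emph{Step 1: moving $X$ off the arcs $\alpha_S\times\{z_Q\}$.} Let $M_0$ be $\Omega\times Z$ with the boxes removed. It is simply connected and has dimension at least four, and $M_0\setminus X$ is connected. Hence the parts of the arcs in $M_0$ are isotopic, relative to neighborhoods of their ends, to disjoint arcs in $M_0\setminus X$.

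This isotopy extends to a Hamiltonian one. Indeed, if $v$ is its velocity field, integrate $-\iota_v\omega$ along each arc from the outer end. Then extend to a function whose differential along the arcs is $-\iota_v\omega$. Since only one arc meets each box, the extension can be chosen constant near each box and compactly supported in $\Omega\times Z$. Apply the inverse of the resulting diffeomorphism to $X$. Now $X\subset\Omega\times Z$ misses both the boxes and the arcs.

\emph{Step 2: opening most slices.} Thicken the arcs $\alpha_S$ belonging to $Q$ to disjoint thin rectangles $\Pi_S\subset D(T)$. Identify each of them symplectically with $[-2,2]\times[-\sigma,\sigma]$ so that $\alpha_S=\{y=0\}$, the part $\{x\le-1\}$ lies in $S$, and the part $\{x\ge1\}$ lies outside $\overline\Omega$. Apply Lemma \ref{lem:open} in each $\Pi_S\times Q$, with the same $\lambda$ and $k$.

For a cell $c\subset Q$, let $X_c\subset D(T)$ be the projection of $X\cap(\CC\times c)$. The connected set $S\setminus\Pi_S$ misses $X_c$. It is joined to infinity in the complement of $X_c$ by the graph from Lemma \ref{lem:open} followed by a radial ray. Therefore $X_c$ lies in a smooth closed disc in $D(T)$ of area less than
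\[
T_c=T-\sum_S\operatorname{area}(S\setminus\Pi_S).
\]

\emph{Step 3: making the discs round.} By (S2), a Hamiltonian isotopy of $D(T)$ takes this disc into $D(T_c)$. Multiply its Hamiltonian by a function of $z$ which is $1$ near $c$, choosing disjoint supports for different cells. After these isotopies $X$ lies in $D(T)\times Z$, and over each cell $c$ it lies in $D(T_c)\times c$.

Choose $H\in C_c^\infty(Z)$ with $0\le H\le T$ such that $H\ge T_c$ on each cell $c$, with equality on most of $c$, and $H=T$ on the part of the projection of $X$ outside the cells. Then $X\subset\{a<H\}$. For $\sigma$ small and $\lambda$ close to $1$, inequality \eqref{eq:boxes} allows us to achieve $\int H<\vol X+\eta$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and its corollaries}

A symplectic embedding of an open polydisc into $\CC^N$ agrees, on any compact subset, with a compactly supported Hamiltonian diffeomorphism. This is the extension after restriction principle; see \cite{Sch}. We use it whenever we apply Theorem \ref{thm:guth}.

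\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $A\ge C_1$ with $4A^2\ge C_1+5$. Fix $b_0$ such that $Z$ contains a translate of $P^n(\Gamma b_0)$. By scaling we may assume that $b=b_0$. By Theorem \ref{thm:guth}, $X$ can be moved into $\CC\times Z$. By Proposition \ref{prop:under} with $\eta=1$ and Proposition \ref{prop:squeeze}, it can then be moved into
\[
D\bigl(4A^2+\vol X/\vol U\bigr)\times U.
\]
By (S2), any compact subset of $U$ can be moved into $P^n(4A^2)$. So $C=4A^2/b_0$ works.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:guth}]
Let $C'$ be the constant of Theorem \ref{thm:main} and put $b=C^{-1}\min b_i$. If $X\subset Z^N(b)$, then $\widehat X\subset Z^N(b)$. So $\widehat X$ can be moved into a polydisc whose smallest factor has area $C'b$ and whose volume is at most $(C^{-1}+(C'/C)^N)\vol P$. For large $C$, Theorem \ref{thm:guth} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fill}]
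Schlenk \cite{Sch} proved that the supremum of the fractions of $\vol M$ which can be filled by a rescaled copy of $P(T,1,\dots,1)$ tends to $1$ as $T\to\infty$. Hence $M$ contains a polydisc $P(T',b',\dots,b')$ of volume greater than $(1-\eta/2)\vol M$, with $(b')^N<\eta\vol M/2$. Apply Theorem \ref{thm:main} with $b=b'/C$.
\end{proof}

\section{Proof of Theorem \ref{thm:order}}\label{sec:order}

Write $\varphi\lesssim_c\psi$ if $\rho(\psi^{-1}\varphi)\le c$. Such inequalities can be chained and multiplied, and the constants add. The following proposition is proved in Section \ref{sec:toric}.

\begin{proposition}\label{prop:descent}
Let $n\ge6$. There are a nonnegative $e\in C_c^\infty(\CC^n)$ with $\int e=1$ and a constant $C_2\ge1$ with the following property. Put $e_j(z)=4^{nj}e(2^jz)$. If $A\ge C_2$, then $\supp e\subset U$ and
\[
\varphi_{te}\lesssim_{C_2\eta^{-4}}\varphi_{(1+\eta)te_1}\qquad\text{for all }t\ge0,\ 0<\eta\le1.
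\]
\end{proposition}

The constant does not depend on $t$. Conjugating by a dilation, we obtain the same inequality between $e_i$ and $e_{i+1}$ with the constant $4^{-i}C_2\eta^{-4}$. Take $\eta=2^{-i/4}$ and put $1+\varepsilon_j=\prod_{i\ge j}(1+2^{-i/4})$. Then $\varepsilon_j\to0$ and
\begin{equation}\label{eq:descent}
\varphi_{te_j}\lesssim_{2^{1-j}C_2}\varphi_{(1+\varepsilon_j)te_k}\qquad(k\ge j,\ t\ge0).
\end{equation}

Let $\supp e$ lie in the open cube of side $l$ centered at $0$. A \emph{lattice function of level $k$} is a sum $\chi=\sum_vc_v\,e_k(\,\cdot-v)$. Here $v$ runs over the points of $2^{-k}l\,\ZZ^{2n}$ for which the closed cube $Q_v$ of side $2^{-k}l$ centered at $v$ lies in $U$. Lattice functions of the same level Poisson commute.

\begin{lemma}\label{lem:lattice}
There is $\kappa\in(0,1)$, depending only on $e$, such that the following hold.
\begin{enumerate}
\item Let $c>0$. If $k$ is large, every lattice function $\chi$ of level $k$ satisfies $\varphi_{te_k}\lesssim_c\varphi_\chi$, where $t=\int\chi$.
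\item Let $\psi\ge\id$. If $k$ is large, there is a lattice function $\chi\ge0$ of level $k$ with $\varphi_\chi\le\psi$ and $\int\chi\ge\kappa\Cal\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coefficients of $te_k-\chi$ form a function with sum zero on a box in a lattice. Taking partial sums in one direction after another gives
\[
te_k-\chi=\sum_{i=1}^{2n}(G_i-G_i\circ\tau_i),
\]
where $\tau_i$ is the translation by $2^{-k}l$ in the $i$-th direction, and $G_i$ and $G_i\circ\tau_i$ are lattice functions. Cutting off a linear Hamiltonian, we may replace $\tau_i$ by an element of $\Ham_c(U)$ with $\rho(\tau_i^{\pm1})\le2^{-k}lA$. The time-one map of $G_i-G_i\circ\tau_i$ is a product of conjugates of $\tau_i$ and $\tau_i^{-1}$. Hence $\rho(\varphi_\chi^{-1}\varphi_{te_k})\le4n2^{-k}lA$.

(2) Write $\psi=\varphi_P$ with $P\ge0$. We may assume that $P\ne0$. Choose smooth functions $c_v(t)\ge0$ such that $c_v(t)\max e_k$ is at most, and is close to, the minimum of $P_t\circ\varphi_P^t$ on $Q_v$. Let $\chi_t$ be the corresponding lattice function and $\xi_t$ its isotopy. Then $\chi_t\circ\xi_t=\chi_t$, and $\xi_1=\varphi_\chi$ with $\chi=\int_0^1\chi_t\,dt$. The path $\varphi_P^t\xi_t^{-1}$ is generated by $P_t-\chi_t\circ(\varphi_P^t)^{-1}\ge0$, so $\varphi_\chi\le\psi$. By convergence of Riemann sums, the required bound holds for large $k$ with $\kappa=(2l^{2n}\max e)^{-1}$.
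\end{proof}

\begin{lemma}\label{lem:absorb}
For every $T>0$ there is $j$ such that $\varphi_{Te_j}\lesssim_1\psi$ for all $\psi\ge\id$ with $\Cal\psi\ge T+1$.
\end{lemma}

\begin{proof}
Choose $m$ with $(1-\kappa)^m(T+1)\le1/2$. Then choose $j$ with $\varepsilon_jT\le1/2$ and $m2^{1-j}C_2\le1/2$.

Given $\psi_0=\psi$, apply Lemma \ref{lem:lattice}(2) $m$ times. We obtain lattice functions $\chi_i\ge0$ of levels $k_i\ge j$ such that $\psi_i=\psi_{i-1}\varphi_{\chi_i}^{-1}\ge\id$ and $\Cal\psi_i\le(1-\kappa)\Cal\psi_{i-1}$. We take the levels so large that Lemma \ref{lem:lattice}(1) holds with $c=1/(2m)$.

The numbers $t_i=\int\chi_i$ have sum at least $T+1/2$. So we can write $T=\sum T_i$ with $0\le(1+\varepsilon_j)T_i\le t_i$. By \eqref{eq:descent},
\[
\varphi_{T_ie_j}\lesssim_{1/(2m)}\varphi_{t_ie_{k_i}}\lesssim_{1/(2m)}\varphi_{\chi_i}.
\]
Multiplying, we get $\varphi_{Te_j}\lesssim_1\varphi_{\chi_m}\cdots\varphi_{\chi_1}\le\psi$.
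\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Let $Z$ be an open cube whose closure lies in $\{e>0\}$, and let $\varphi\in\Ham_c(Z)$. Then $\varphi\le\varphi_{te}$ for some $t>0$. Put $T=(1+\varepsilon_0)t$ and take $j$ from Lemma \ref{lem:absorb}. By \eqref{eq:descent}, $\varphi\lesssim_{2C_2}\varphi_{Te_j}$.

Put $s=2C_2+2+|\Cal\varphi|/\vol U$. By \eqref{eq:cutoff}, there is a cutoff $E$ such that
\[
\psi=\varphi_{Te_j}\varphi_{sE}\varphi^{-1}\ge\id\qquad\text{and}\qquad s\int E\ge\Cal\varphi+1.
\]
Then $\Cal\psi\ge T+1$, so $\rho(\varphi\varphi_{sE}^{-1})=\rho(\psi^{-1}\varphi_{Te_j})\le1$. Therefore $\rho(\varphi)\le s+1$, and we can take $C_1=2C_2+3$.
\end{proof}

\section{Rearranging fibers of the moment map}\label{sec:toric}

We now prove Proposition \ref{prop:descent}. Fix $L=4000$. Let $\Phi\colon\CC^m\to[0,\infty)^m$ be the moment map $\Phi(z)=(a(z_1),\dots,a(z_m))$. It pushes Lebesgue measure forward to Lebesgue measure. Put $\mathcal T^m=C_c^\infty([0,2L)^m)$.

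\subsection{Relations}

\begin{definition}
A function $f\in\mathcal T^m$ is a \emph{relation with $q$ terms} if $f=f_1+\dots+f_q$ with $f_i\in\mathcal T^m$, and there are $\theta_i\in\Ham_c(P^m(2L))$ such that the functions $f_i\circ\Phi\circ\theta_i$ Poisson commute pairwise and have nonnegative sum. The \emph{length} $\len f$ of $f\in\mathcal T^m$ is the least total number of terms in an expression of $f$ as a sum of relations, or $\infty$ if there is no such expression.
\end{definition}

The length is subadditive. It is invariant under positive multiples and under permutations of the variables. Nonnegative functions have length at most one, and functions of finite length have nonnegative integral.

\begin{lemma}\label{lem:length}
We have $\len(f\otimes g)\le\len f\cdot\len g$. Moreover, there is a constant $C_3=C_3(n)$ such that $\rho(\varphi_{-f\circ\Phi})\le C_3\len f$ for all $f\in\mathcal T^n$ and all $A\ge C_3$.
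\end{lemma}

\begin{proof}
The tensor products of two commuting families commute. A product of Hamiltonian isotopies of the factors can be cut off outside a smaller polydisc which contains all the supports. This gives the first claim.

For the second claim, take $A$ so large that a fixed $\sigma\in\Ham_c(U)$ displaces $P^n(2L)$. If $\varphi,\theta\in\Ham_c(P^n(2L))$, then $\sigma\varphi\sigma^{-1}$ commutes with both. Hence $[\varphi,\theta]=[[\varphi,\sigma],\theta]$, and
\[
\rho([\varphi,\theta])\le c:=2\rho(\sigma)+2\rho(\sigma^{-1}).
\]
Thus $\varphi\lesssim_c\theta^{-1}\varphi\theta$. For a relation with $q$ terms we obtain
\[
\varphi_{-f\circ\Phi}=\prod_i\varphi_{-f_i\circ\Phi}\lesssim_{qc}\prod_i\varphi_{-f_i\circ\Phi\circ\theta_i}\le\id.
\]
The general case follows from subadditivity.
\end{proof}

We need four kinds of relations. The first comes from unitary maps. If $g$ is supported in $[0,L)^m$ and $\sigma$ exchanges two variables, then $g-g\circ\sigma$ is a relation with two terms.

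The second comes from planar discs. For $\varepsilon\in(0,1]$ and $b\ge0$, choose a smooth function $i_b$ with values in $[0,1]$ which is $1$ on $[0,b]$ and is supported in $[0,b+\varepsilon)$. For $0\le b,c\le103$ the function
\begin{equation}\label{eq:discs}
r_{b,c}=i_{b+c+3\varepsilon}-i_b-i_c
\end{equation}
is a relation with three terms. Indeed, the two smaller discs can be placed disjointly inside $D(b+c+3\varepsilon)$.

For the third kind, denote the variables of $\mathcal T^6$ by $(u,v,a_0,a_1,a_2,a_3)$.

\begin{lemma}\label{lem:chekanov}
Let $g\in\mathcal T^6$ be supported in $\{u<v<1<a_0\}$, and let $\tau g$ be its translate by $v-u$ in the positive $a_0$-direction. If $g$ and $\tau g$ are supported in $[0,L)^6$, then $g-\tau g$ is a relation with two terms.
\end{lemma}

\begin{proof}
Let $w_1,w_2,z_0$ be the complex coordinates corresponding to $u,v,a_0$. On $\{z_0\ne0\}$, replace $w_1$ by $w_1'=w_1z_0/|z_0|$ and $a_0$ by $a_0'=a_0-u$, keeping the angle of $z_0$ and the other coordinates. These are again Darboux coordinates.

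Take a Hermitian form in $(w_1',w_2)$ whose time-one map exchanges $w_1'$ and $w_2$. Cut it off by a function of the conserved quantities $u+v$, $a_0'$, $a_1,a_2,a_3$, supported where $a_0'>0$ and $u+v<2$. Over $\supp g$, the time-one map takes the fiber of $\Phi$ with coordinates $(u,v,a_0)$ onto the fiber with coordinates $(v,u,a_0+v-u)$. Compose it with the exchange of $w_1$ and $w_2$.
\end{proof}

The fourth kind is the essential one. For $R>0$ put
\[
h_R(b)=\frac{(R-b)^2}{2R},\qquad k_R(b)=\frac{R^2-b^2}{2R}\qquad(0\le b\le R),
\]
and extend both functions by zero to $b\ge R$. Put $\mathbf h_R=\sum_{j=1}^3h_R(a_j)$ and $\mathbf k_R=\sum_{j=1}^3k_R(a_j)$.

\begin{proposition}\label{prop:lantern}
Let $R=100$, $\alpha\in[1000,1004]$ and $0<\varepsilon\le1$. There are $\Psi_1,\Psi_2\in\Ham_c(P^4(2L))$ which preserve $\max(a_j,R)$ for $j=1,2,3$, such that the images of $P^4(L)\cap\{a_0<\alpha-\mathbf h_R\}$ under $\Psi_1$ and $\Psi_2$ are disjoint and lie in $\{a_0<2\alpha+\varepsilon-\mathbf k_R\}$.
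\end{proposition}

We prove this in Section \ref{sec:lantern}. For $\alpha\in[1000,1003]$ choose smooth functions $f^0,f^1$ of $(a_0,\dots,a_3)$ with values in $[0,1]$ such that
\begin{itemize}
\item $f^1=1$ on $\{a_0\le\alpha-\mathbf h_{100}\}$ and $\supp f^1\subset\{a_0<\alpha+\varepsilon-\mathbf h_{100}\}$;
\item $f^0=1$ on $\{a_0\le2\alpha+3\varepsilon-\mathbf k_{100}\}$ and $\supp f^0\subset\{a_0<2\alpha+4\varepsilon-\mathbf k_{100}\}$.
\end{itemize}
Put $f_\alpha=f^0-2f^1$. Call a smooth function $\lambda\ge0$ of $(u,v,a_1,a_2,a_3)$ a \emph{lantern weight} if it is compactly supported where all variables are less than $L$ and depends on each $a_j$ only through $\max(a_j,100)$. Then $\lambda f_\alpha$ is a relation with three terms. To see this, apply Proposition \ref{prop:lantern} with $\alpha+\varepsilon$. The maps $\Psi_i$ preserve $\lambda$, and they move the support of $\lambda f^1$ to two disjoint subsets of an open set on which $f^0=1$.

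\subsection{Measures which satisfy the relations}

We show that a measure which is nonnegative on these relations is close to a multiple of Lebesgue measure. Let $I_b$ be the indicator function of $[0,b)$ and $\ell$ that of $[1,2)$. For a measure $\nu$ and bounded Borel functions $p_i$, write $\langle p_0,p_1,p_2,p_3\rangle=\int p_0\otimes p_1\otimes p_2\otimes p_3\,d\nu$.

\begin{lemma}\label{lem:measure}
Let $50\le R\le100$ and $0<\eta\le1$. Let $\nu$ be a Borel measure on $[0,30R)^4$ of mass at most one. Assume that $\nu$ is symmetric in the four variables and $1$-periodic in $a_0$ on $\{a_0\ge1\}$, and that the following hold.
\begin{enumerate}
\item $\langle p_0,p_1,p_2,p_3\rangle\ge0$ whenever $p_2,p_3\ge0$ and each of $p_0,p_1$ is nonnegative or has the form $I_{b+c+\eta}-I_b-I_c$ with $0\le b,c\le R+1$.
\item For $10R\le\alpha\le10R+1$, with $B=\{a_1,a_2,a_3<R+1\}$,
\[
2\nu\bigl(B\cap\{a_0<\alpha-\mathbf h_R\}\bigr)\le\nu\bigl(B\cap\{a_0<2\alpha+\eta-\mathbf k_R\}\bigr).
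\]
\end{enumerate}
Let $q\in C_c^\infty([0,R))$ have integral zero, and let $0\le p_1,p_2,p_3\le I_R$. Then
\[
|\langle q,p_1,p_2,p_3\rangle|\le C_4\,\eta\max|q'|,
\]
where $C_4$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $J=I_{R+1}$ and $\Delta_b=(b+\eta)\ell-I_b$ for $0\le b\le R+1$.

\emph{Step 1: $\Delta_b$ is also allowed as $p_0$ and $p_1$ in \textup{(1)}.} Fix $p_1,p_2,p_3$ as in (1). The function $G(c)=\langle c\ell-I_c,p_1,p_2,p_3\rangle$ is bounded, and it is $1$-periodic for $c\ge1$. By (1),
\[
G(c+b+\eta)\le G(c)+\langle\Delta_b,p_1,p_2,p_3\rangle.
\]
Taking the infimum over $c\in[1,2)$ shows that the last term is nonnegative. Now repeat the argument in the second variable, with $p_0=\Delta_b$.

In particular $E(b)=\langle\Delta_b,\ell,J,J\rangle$ is nonnegative. It is $1$-periodic for $b\ge1$. From $\langle\Delta_b,\Delta_{R+1},J,J\rangle\ge0$ we get
\begin{equation}\label{eq:JE}
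\langle\Delta_b,J,J,J\rangle\le(R+2)E(b).
\end{equation}
Put $\beta_0=\int_0^1E$ and $\beta=\int_1^2E$.

\emph{Step 2: averaging \textup{(2)}.} Put $\overline\Delta=\int_1^2(b\ell-I_b)\,db$. For $x\ge1$ and $j=1,2$, the functions
\[
\frac1j\int_x^{x+j}I_b\,db\qquad\text{and}\qquad(x+j/2)\ell-\overline\Delta
\]
agree on $[0,1)$, and their restrictions to $[1,\infty)$ have the same sum over each class modulo $\ZZ$. By periodicity, one may replace the other in the variable $a_0$ under $\nu$, even if $x$ depends on $a_1,a_2,a_3$. Average (2) over $\alpha$ and make this replacement on both sides. After cancellation we obtain
\[
\int_B\ell(a_0)(\mathbf k_R-2\mathbf h_R)\,d\nu\le\langle\overline\Delta+\eta\ell,J,J,J\rangle=\int_1^2\langle\Delta_b,J,J,J\rangle\,db.
\]
Put $g=k_R-2h_R$. By symmetry and \eqref{eq:JE},
\begin{equation}\label{eq:gain}
3\langle g,\ell,J,J\rangle\le(R+2)\beta.
\end{equation}

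\emph{Step 3: a lower bound.} On $[0,R]$ we have $g'(b)=2-3b/R$. Also $g(R)=0$, $g(0)=-R/2$ and $\int g=0$. Integration by parts gives
\[
g=\int_0^Rg'(b)\Delta_b\,db+\eta g(0)\ell.
\]
Since $E$ is nonnegative, and periodic for $b\ge1$,
\[
\int_0^Rg'E\ \ge\ \beta_0+\beta\sum_{i=2}^{\lfloor R\rfloor}\Bigl(2-\frac{3i}R\Bigr)-\beta\ \ge\ \beta_0+\Bigl(\frac R2-7\Bigr)\beta.
\]
Together with \eqref{eq:gain}, this yields
\[
3\beta_0+(R/2-23)\beta\le3R\eta/2.
\]
This is where the factor $3$ in \eqref{eq:gain} is needed: it makes the coefficient of $\beta$ positive. Since $R\ge50$, we obtain $\beta_0+\beta\le R\eta$, and so $\int_0^RE\le R^2\eta$.

Finally, $q=\int_0^Rq'(b)\Delta_b\,db+\eta q(0)\ell$ and $|q(0)|\le R\max|q'|$. By Step 1 and \eqref{eq:JE}, we have $0\le\langle\Delta_b,p_1,p_2,p_3\rangle\le(R+2)E(b)$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:descent}}

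\begin{lemma}\label{lem:exchange}
Let $\chi\in\mathcal T^2$ be nonnegative and supported in a compact rectangle $Q\subset\{0<u<v<1\}$. Let $p,p'\in\mathcal T^4$ be tensor products of nonnegative functions of one variable, supported in $[0,1)^4$, with $\int p=\int p'=1$. Then
\[
\len\bigl(\chi\otimes((1+\eta)p'-p)\bigr)=O(\eta^{-4})\qquad(0<\eta\le1).
\]
\end{lemma}

\begin{proof}
Let $V=C_c^\infty(Q\times[0,L)^4)$ and $0<\varepsilon\le1/6$. Let $\mathcal C\subset V$ be the convex cone generated by the following elements of $V$:
\begin{enumerate}
\item nonnegative functions;
\item the functions $g-g\circ\sigma$, where $\sigma$ exchanges two of $a_0,\dots,a_3$, and the functions $g-\tau g$, where $g,\tau g\in V$ and $g$ is supported in $\{a_0>1\}$;
\item the functions $\lambda\,r_{b,c}(a_0)$ and $\lambda\,r_{b,c}(a_0)\,r_{b',c'}(a_1)$, where $b,c,b',c'\in\varepsilon\ZZ\cap[0,103]$ and $\lambda\ge0$ is a function of the remaining variables;
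\item the functions $\lambda f_\alpha$, where $\alpha\in\varepsilon\ZZ\cap[1000,1003]$ and $\lambda$ is a lantern weight defined for $(u,v)\in Q$.
\end{enumerate}
For fixed parameters each family is closed under addition, and there are $O(\varepsilon^{-4})$ families. Hence
\begin{equation}\label{eq:len}
\len(\chi g)=O(\varepsilon^{-4})\qquad\text{uniformly in }g\in\mathcal C.
\end{equation}
It suffices to show that $f=(1+K\varepsilon)p'-p$ lies in $\mathcal C$ for a fixed large $K$ and all small $\varepsilon$. Larger values of $\eta$ then follow by adding a nonnegative function.

Let $w_1\ge0$ be smooth, equal to $1$ on $[0,3]$ and supported in $[0,4)$. Put $w=w_1^{\otimes4}\in V$. On $Q$ the number $v-u$ is less than $1$ and bounded away from $0$. So, by partitions of unity and finitely many of the moves (2), any $g\in V$ can be replaced by a function supported in $Q\times[0,3)^4$. Therefore
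\[
S(g)=\inf\{c\in\RR\mid cw-g\in\mathcal C\}
\]
is less than $+\infty$. Elements of $\mathcal C$ have nonnegative integral, so $S$ is a finite sublinear functional.

Suppose that $f\notin\mathcal C$. Then $S(-f)\ge0$. The Hahn--Banach theorem gives a linear functional $m\le S$ with $m(-f)=S(-f)$. It satisfies $m\ge0$ on $\mathcal C$, $m(w)=1$ and $m(f)\le0$. By (1), it is a Radon measure.

Let $\pi$ be the projection of the measure $wm$ to $Q$. The moves (2) commute with multiplication by functions on $Q$. Hence, for every $g\in V$, the projection of $gm$ is absolutely continuous with respect to $\pi$. So we can disintegrate $m=\int_Q\nu_{u,v}\,d\pi$, with $\nu_{u,v}(w)=1$. Using countable dense families of test functions, we find that almost every $\nu=\nu_{u,v}$ has the following properties. It is symmetric, it is $(v-u)$-periodic in $a_0$ on $\{a_0>1\}$, and it is nonnegative on the functions (3) and (4) with $(u,v)$ fixed. By periodicity, its mass on $[0,3000)^4$ is bounded by an absolute constant.

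Choose an integer multiple $d$ of $v-u$ in $(1,2]$ and divide all four variables by $d$. After division by the bound on the mass, $\nu$ satisfies the hypotheses of Lemma \ref{lem:measure} with $R=100/d$ and $\eta=6\varepsilon$. Indeed, in the original variables, round $b$, $c$ and $\alpha$ up to numbers $\bar b$, $\bar c$ and $\bar\alpha$ in $\varepsilon\ZZ$. Then
\begin{align*}
I_{b+c+6\varepsilon}-I_b-I_c&\ge r_{\bar b,\bar c},\\
\mathbf 1_{\{a_0<2\alpha+6\varepsilon-\mathbf k_{100}\}}-2\cdot\mathbf 1_{\{a_0<\alpha-\mathbf h_{100}\}}&\ge f_{\bar\alpha},
\end{align*}
and the indicator function of $[0,100+d)^3$ is a bounded pointwise limit of lantern weights.

Apply Lemma \ref{lem:measure} to one factor at a time, using symmetry. This gives
\[
\nu(p)=\Bigl(\int w\Bigr)^{-1}+O(\varepsilon),\qquad\nu(p')=\Bigl(\int w\Bigr)^{-1}+O(\varepsilon),
\]
with constants depending only on $p$, $p'$ and $w$. So, for a fixed large $K$ and all small $\varepsilon$, we have $\nu_{u,v}(f)>0$ almost everywhere. This contradicts $m(f)\le0$.
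\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
Choose nonnegative smooth functions $\beta_1,\dots,\beta_n$ of integral one, supported in disjoint closed subintervals of $(0,1)$ arranged in increasing order. Put $\beta_i'(b)=4\beta_i(4b)$ and $e=(\bigotimes\beta_i)\circ\Phi$. Then $e_1=(\bigotimes\beta_i')\circ\Phi$.

Replace $\beta_3,\dots,\beta_n$ one at a time by $(1+\eta')\beta_3',\dots,(1+\eta')\beta_n'$, with the first two variables in the role of $(u,v)$. Then replace $\beta_1$ and $\beta_2$ in the same way, with the third and fourth variables in that role. Since $n\ge6$, Lemmas \ref{lem:exchange} and \ref{lem:length} show that each replacement adds a function of length $O(\eta'^{-4})$. Taking $(1+\eta')^n=1+\eta$, we get
\[
\len\Bigl((1+\eta)\bigotimes\beta_i'-\bigotimes\beta_i\Bigr)=O(\eta^{-4}).
\]
Multiplication by $t>0$ does not change the length, so Lemma \ref{lem:length} gives the proposition.
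\end{proof}

\section{The lantern packing}\label{sec:lantern}

It remains to prove Proposition \ref{prop:lantern}. We first show that the lantern relation holds for three uniform twists of a disc, up to an arbitrarily small error in the Hamiltonians.

\begin{lemma}\label{lem:lantern}
For every $R,\delta>0$ there are time-dependent Hamiltonians $H_1,H_2,K$, compactly supported in $D(R)$, and $\gamma_1,\gamma_2\in\Ham_c(D(R))$ such that
\[
\varphi_{H_1}\varphi_{H_2}=\varphi_K,\qquad|H_{i,t}-h_R\circ a\circ\gamma_i|<\delta,\qquad|K_t-k_R\circ a|<\delta.
\]
\end{lemma}

\begin{proof}
By scaling, assume that $R=1$. Let $\Sigma=(\RR^2/\ZZ^2)/\pm1$, with the area form $2\,dx\wedge dy$. It has four cone points $o_0,\dots,o_3$, where $o_0$ is the origin. Doubling the angle at these points makes $\Sigma$ a smooth symplectic sphere of area one. Let $s=\pi(x^2+y^2)$ near $o_0$. Identify $\Sigma\setminus\{o_0\}$ symplectically with $D(1)$ so that $1-a=s$ near $o_0$.

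Write $\|\cdot\|$ for the distance to $\ZZ$ and put
\[
b_1=2\|x\|,\qquad b_2=2\|y\|,\qquad b_3=2\|x-y\|.
\]
The levels $b_i=0$ and $b_i=1$ are arcs joining cone points. Between them $b_i$ generates a free circle action, and $\{b_i\le c\}$ has area $c$. In this region the time-one maps of $b_i^2/2$ and of $(1-b_i)^2/2$ are both equal to $A_i$, where
\begin{gather*}
A_1(x,y)=(x,y+2x),\qquad A_2(x,y)=(x-2y,y),\\
A_3(x,y)=(3x-2y,2x-y).
\end{gather*}
We have $A_1A_2A_3=-1$, which is the identity of $\Sigma$. We now smooth this identity at a small scale $\varepsilon$.

\emph{Step 1: smoothing the maps.} Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\chi=\chi_0(r/\varepsilon)$, where $r$ is the flat distance to the set of cone points. Then $\chi=1$ on $\{6\varepsilon\le b_i\le1-6\varepsilon\}$. Define $L_i$ to be the time-one map of $\chi b_i^2/2$ on $\{b_i\le1/2\}$ and of $\chi(1-b_i)^2/2$ on $\{b_i\ge1/2\}$. This is a symplectomorphism of $\Sigma$ which is the identity near the cone points.

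The unperturbed trajectories which meet $\{\chi\ne1\}$ have speed $O(\varepsilon)$. So $L_i=A_i$ outside discs of radius $O(\varepsilon)$ about the cone points. Near each cone point, $L_i$ is the dilation by $\varepsilon$ of a map independent of $\varepsilon$. Consequently $\Theta=L_1L_2L_3$ is supported in the discs $U_0,\dots,U_3$ of radius $\kappa\varepsilon$ about the cone points, for a constant $\kappa$. In each of them it is the dilation of a fixed map which is the identity near the center. We take $\kappa$ so large that the Hamiltonians given by (S1) and (S3) for these fixed maps have their standard form outside radius $\kappa/2$.

\emph{Step 2: Hamiltonians for $L_i$.} Put $\kappa'=3\kappa+6$. The annulus $\{\kappa'\varepsilon\le b_i\le1-\kappa'\varepsilon\}$ misses $\overline U_0$. By (S2), there is $\gamma_i\in\Ham_c(D(1))$, equal to the identity near $\overline U_0$, such that $m_i=(1-a)\circ\gamma_i$ equals $b_i$ on this annulus. Then $m_i=b_i+O(\varepsilon)$ everywhere, and $\varphi_{m_i}=\id$. Put
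\[
H_{i,t}=\begin{cases}\chi b_i^2/2&\text{on }\{b_i\le1/2\},\\ m_i-\frac12+\bigl(\chi(1-b_i)^2/2\bigr)\circ\varphi_{m_i}^{-t}&\text{on }\{b_i\ge1/2\}.\end{cases}
\]
This is a smooth Hamiltonian with compact support in $D(1)$. It satisfies $\varphi_{H_i}=L_i$ and $H_{i,t}=m_i^2/2+O(\varepsilon)$.

\emph{Step 3: a Hamiltonian for $\Theta$.} By (S1) and scaling, the parts of $\Theta$ in $U_1,U_2,U_3$ are generated by Hamiltonians of size $O(\varepsilon^2)$ supported in these discs. By (S3), the part in $U_0$ is generated by a Hamiltonian of size $O(\varepsilon^2)$ on $U_0$ which vanishes near $o_0$ and equals $\mu s+\varepsilon^2c(t)$ near $\partial U_0$. Here $\mu\in\ZZ$ is independent of $\varepsilon$. Extend this Hamiltonian by $\mu m_3+\varepsilon^2c(t)$. Its time-one map is the identity outside $U_0$.

Composing these isotopies gives an isotopy $\Theta_t$ from $\id$ to $\Theta$. It changes $m_3$ by $O(\varepsilon)$, and it is generated by a compactly supported Hamiltonian $G_t=\mu m_3+O(\varepsilon^2)$. Applying the Calabi homomorphism to $L_1L_2L_3=\Theta$ gives $3/6=\mu/2+O(\varepsilon)$. Hence $\mu=1$.

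Therefore $L_1L_2=\Theta L_3^{-1}$ is generated by
\[
G_t-H_{3,1-t}\circ\Theta_t^{-1}=m_3-m_3^2/2+O(\varepsilon)=k_1\circ a\circ\gamma_3+O(\varepsilon).
\]
Also $m_i^2/2=h_1\circ a\circ\gamma_i$. Conjugate everything by $\gamma_3$ and take $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lantern}]
Apply Lemma \ref{lem:lantern} with a small $\delta$ and invert the identity, so that $\varphi_{H_2}^{-1}\varphi_{H_1}^{-1}=\varphi_K^{-1}$. Concatenate $-H_{1,1-t}$ and $-H_{2,1-t}$, using changes of time which are stationary near $t=0,1/2,1$ and have speed at most $2+\delta$. This gives a periodic Hamiltonian $F'$ with
\[
F'_t\ge-2h_R\circ a\circ\gamma_i-O(\delta)\qquad\text{for }(i-1)/2\le t\le i/2.
\]
Let $K_0$ be the function $K_{t=0}$. Then $\varphi_K^{-1}=\varphi_{-K_0}\varphi_W$ with $|W|<2\delta$. Change time so that $W$ vanishes near $t=0,1$, and compose the two isotopies. This gives a periodic Hamiltonian $F$ with $F_t\le-k_R\circ a+O(\delta)$. We have $\varphi_F=\varphi_{F'}$ and $|F|,|F'|\le2R$.

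Let $\Pi_i=\{(i-1)/2<t<i/2\}\subset\CC\setminus\{0\}$ for $i=1,2$. These are disjoint open half-planes, and $\Pi_i\cap D(2b)$ has area $b$. Apply (S2) to a fine nested family of discs. We obtain $\sigma_i\in\Ham_c(D(2\alpha+1))$ such that
\[
\sigma_i(w)\in\Pi_i\quad\text{and}\quad a(\sigma_iw)<2a(w)+\delta\qquad\text{whenever }a(w)\le\alpha.
\]
The map $\sigma_i\times\gamma_i^{-1}\times\gamma_i^{-1}\times\gamma_i^{-1}$ takes $\{a_0<\alpha-\mathbf h_R\}$ into the part of $Y_3(2\alpha+O(\delta),F')$ which lies over $\Pi_i$. So the two images are disjoint.

Since $2\alpha>18R$, Lemma \ref{lem:graph}(a) applies with $r=3$ and $c=2R$. It gives a single isotopy which carries both images into
\[
Y_3(2\alpha+O(\delta),F)\subset\{a_0<2\alpha+O(\delta)-\mathbf k_R\}.
\]
For small $\delta$, this set lies in $\{a_0<2\alpha+\varepsilon-\mathbf k_R\}$.

All the Hamiltonians used here commute with $a_j$ where $a_j\ge R$, for $j=1,2,3$, and with $a_0$ where $a_0\ge3900$. Multiply them by $\chi\circ\Phi$, where $\chi\in\mathcal T^4$ equals $1$ on $[0,L]^4$. The flows are unchanged on $P^4(L)$, they become compactly supported in $P^4(2L)$, and they still preserve $\max(a_j,R)$. This gives $\Psi_1$ and $\Psi_2$.
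\end{proof}

\begin{thebibliography}{ElP00}

\bibitem[BCC]{BCC} J. Brendel, J.-P. Chass\'e and L. C\^ot\'e, \emph{A note on the cardinality of Lagrangian packings}, arXiv:2604.20628.

\bibitem[BS]{BS} F. Bro\'ci\'c and E. Shelukhin, \emph{A counterexample to Lagrangian Poincar\'e recurrence}, preprint, 2024.

\bibitem[Ch]{Ch} Yu. V. Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. \textbf{223} (1996).

\bibitem[Ed]{Ed} O. Edtmair, \emph{Packing stability and the subleading asymptotics of symplectic Weyl laws}, arXiv:2509.15390.

\bibitem[ElP93]{ElP93} Y. Eliashberg and L. Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. \textbf{4} (1993).

\bibitem[ElP00]{ElP00} Y. Eliashberg and L. Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. \textbf{10} (2000).

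\bibitem[EP06]{EP06} M. Entov and L. Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. \textbf{81} (2006).

\bibitem[Fa]{Fa} S. Faisal, \emph{Packing integral Lagrangian tori}, arXiv:2612.00357.

\bibitem[Gu]{Gu} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. \textbf{172} (2008).

\bibitem[HK]{HK} R. Hind and E. Kerman, \emph{Packing Lagrangian tori}, Geom. Topol. \textbf{28} (2024).

\bibitem[KO]{KO} M. Kawasaki and R. Orita, \emph{Existence of pseudoheavy fibers of moment maps}, arXiv:1901.09395.

\bibitem[LM]{LM} F. Lalonde and D. McDuff, \emph{Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, II}, Invent. Math. \textbf{122} (1995).

\bibitem[MSV]{MSV} C. Y. Mak, Y. Sun and U. Varolgunes, \emph{A characterization of heaviness in terms of relative symplectic cohomology}, arXiv:2301.12625.

\bibitem[Mc]{Mc} D. McDuff, \emph{Geometric variants of the Hofer norm}, J. Symplectic Geom. \textbf{1} (2002).

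\bibitem[OA]{OA} OpenAI, \emph{Symplectic ball packings in higher dimensions}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[PS]{PS} L. Polterovich and E. Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. \textbf{159} (2023).

\bibitem[Sch]{Sch} F. Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter Expositions in Mathematics \textbf{40}, 2005.

\bibitem[Scm]{Scm} J. Schmitz, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, preprint, 2024.

\bibitem[Si]{Si} J.-C. Sikorav, \emph{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\end{thebibliography}

\end{document}
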